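\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sp}{Speh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inv}{inv}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Flat tori and the top cohomology of $SL(n,\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of flat $n$-tori, which contains the Jacobians of metric graphs of rank $n$, has no compactly supported rational cohomology below degree $2n-1$, with or without orientations. Consequently $H^j(SL(n,\ZZ);\QQ)=0$ for $j>\binom{n-1}2$, as conjectured by Church, Farb and Putman. In degree $\binom{n-1}2$ and for $n\geq3$ the dimension is the number of compositions of $n-1$ into odd parts greater than $1$. We also obtain a vanishing theorem with twisted coefficients and the corresponding results for the top weight cohomology of the moduli space of abelian varieties.
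\end{abstract}

\maketitle

\section*{introduction}

This paper determines where the rational cohomology of $SL(n,\ZZ)$ ends. The virtual cohomological dimension of this group is $\binom n2$ \cite{BS}. Church, Farb and Putman \cite{CFP} conjectured that the cohomology vanishes in degree $\binom n2-i$ whenever $i<n-1$. We prove their conjecture and compute the next group.

Let $p(m)$ be the number of ways to write $m$ as an ordered sum of odd integers $\geq3$. Thus $\sum p(m)x^m=(1-x^2)/(1-x^2-x^3)$.

\begin{thm}\label{thm:main}
For all $n\geq2$,
\[
 H^j(SL(n,\ZZ);\QQ)=0\quad\text{for } j>\tbinom{n-1}2.
\]
For $n\geq3$ the cohomology in degree $\binom{n-1}2$ has dimension $p(n-1)$. In particular this is the highest nonzero group when $n=4$ or $n\geq6$.
\end{thm}

\begin{rem}
Vanishing in degree $\binom n2-i$ is due to Lee and Szczarba \cite{LS} for $i=0$, to Church and Putman \cite{CP} for $i=1$, and to Br\"uck, Miller, Patzt, Sroka and Wilson \cite{BMPSW} for $i=2$. We know of no earlier proof for general $n$ and any $i\geq3$. Nonzero classes in degree $\binom{n-1}2$ were known: see Brown \cite{Br} and Brown, Chan, Galatius and Payne \cite{BCGP}, and also \cite{AMP}.
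\end{rem}

With twisted coefficients the range depends only on the number of jumps in the highest weight, and not on their size. For codimension at most one, compare \cite{CP}.

\begin{thm}\label{thm:twisted}
Let $V$ be the irreducible algebraic representation with highest weight $\lambda_1\geq\cdots\geq\lambda_n$ and let $d$ be the number of strict inequalities in this list. Then
\[
 H^j(SL(n,\ZZ);V)=0\quad\text{for } j>\tbinom{n-1}2+11d.
\]
\end{thm}

Our starting point is the paper of Igusa, Klein and Williams \cite{IKW}. They use the Jacobian of a metric graph to show that the stable cohomology of $GL(n,\ZZ)$, which is generated by the Borel classes, pulls back to zero on $\Out(F_n)$ in positive degrees. A Jacobian is a flat torus, so it is a point of
\[
 Y_n=GL(n,\ZZ)\backslash GL(n,\RR)/O(n).
\]
We study the cohomology of $Y_n$ at the end opposite to the stable range. It turns out that the Borel classes govern this end as well: the number $p(n-1)$ counts words in them.

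The argument runs as follows. By a theorem of Franke \cite{F1}, $H_c^\ast(Y_n)$ is computed by a complex of automorphic forms. This complex splits according to cuspidal support. A cuspidal support is a partition of $\{1,\dots,n\}$ with a cusp form attached to each part. When all parts are points the summand is a cobar construction on invariant differential forms. This case is also due to Franke \cite{F2}, and the vanishing there comes from a great deal of cancellation.

The main step is to show that the cancellation still takes place along every interval of points when larger parts are present. The larger parts can be moved out of the way by intertwining operators. Only a zero of an $L$-function at its center can prevent this, and each such zero costs at most two degrees. A counting argument then shows that the larger parts add more to the degree than they cost, because cusp forms of level one have large weight. The outcome is the following form of Theorem \ref{thm:main}.

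\begin{thm}\label{thm:compact}
Let $n\geq1$ and let $\chi$ be the trivial character or the determinant of $GL(n,\ZZ)$. Then $H^k_c(Y_n;\chi)=0$ for $k<2n-1$. The dimension of $H_c^{2n-1}(Y_n;\chi)$ is $p(n-1)$ if $\chi=1$. If $\chi=\det$ it is $1$ for $n=2$ and $0$ otherwise.
\end{thm}

The last section applies this to the moduli space of abelian varieties.

\section{Space of flat tori}

From now on coefficients are complex. Put $G=GL(n,\RR)$, $K=O(n)$ and $\Gamma=GL(n,\ZZ)$. Let $X_n=G/K$ be the cone of positive definite forms, so that $Y_n=\Gamma\backslash X_n$. We extend $\chi$ to $G$ as $1$ or $\sgn\det$.

The group $SL(n,\ZZ)$ preserves the orientation of $X_n$. So Poincar\'e duality gives
\begin{equation}\label{eq:PD}
 H^j(SL(n,\ZZ);V)^\ast\cong\bigoplus_\chi H_c^{\binom{n+1}2-j}(Y_n;V^\ast\otimes\chi).
\end{equation}
Since $\binom{n+1}2-\binom{n-1}2=2n-1$, Theorem \ref{thm:compact} implies Theorem \ref{thm:main}.

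By a \emph{module} we mean a $(\fg,K)$-module. For a bounded complex of modules $M$ let $H^\ast(M)$ be its $(\fg,K)$-hypercohomology. Define $b(M)$ to be the least $k$ such that $H^k(M\otimes V)\neq0$ for some irreducible finite dimensional representation $V$ of $G$, or $\infty$ if there is none. A lower bound for $b$ on the quotients of a finite filtration of $M$ is a lower bound for $b(M)$.

Let $S$ be a set of $n$ integers. We say that $M$ has \emph{entries} $S$ if its generalized infinitesimal character is $S$. For example, $|\det|^{(n+1)/2}$ has entries $\{1,\dots,n\}$. We write $M_1\times\cdots\times M_r$ for normalized induction from a block upper triangular subgroup. This operation is exact and associative.

\begin{lem}\label{lem:kostant}
Suppose that $M_1,\dots,M_r$ have disjoint sets of entries $S_1,\dots,S_r$. Let $\inv$ be the number of pairs $u\in S_i$, $u'\in S_j$ with $i<j$ and $u>u'$. Then
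\[
 b(M_1\times\cdots\times M_r)\geq\inv+\sum b(M_i).
\]
\end{lem}

\begin{proof}
This is the usual calculation \cite[III.3]{BW}. Let $P=LN$ be the parabolic subgroup and $\delta$ its modulus. By Shapiro's lemma the cohomology in degree $k$ with coefficients $V$ is
\[
 \bigoplus_j H^{k-j}\bigl(\mathfrak l,K\cap L;\,M_1\otimes\cdots\otimes M_r\otimes\delta^{1/2}\otimes H^j(\mathfrak n;V)\bigr).
\]
By Kostant's theorem at most one constituent of $H^\ast(\mathfrak n;V)$ has the infinitesimal character needed to contribute, and it lies in degree $j=\inv$. Now use the K\"unneth formula.
\end{proof}

Let $\cA_n$ be the module of all automorphic forms on $\Gamma\backslash G$. No central character is imposed, so $\cA_n$ is closed under multiplication by $|\det|^s$ and $\log|\det|$. Constant terms give coassociative maps $\cA_{m+m'}\to\cA_m\times\cA_{m'}$. Their alternating sums make
\[
 \cL_n=\bigoplus_{n_1+\cdots+n_r=n}(\cA_{n_1}\times\cdots\times\cA_{n_r})[-r],\qquad n_i\geq1,
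\]
into a complex, with the $r$-fold products in degree $r$.

\begin{prop}\label{prop:boundary}
$H_c^\ast(Y_n;V)\cong H^\ast(\cL_n\otimes V)$ for every irreducible finite dimensional representation $V$ of $G$.
\end{prop}

\begin{proof}
The cone $X_n$ is the product of $\RR$ with the interior of the Borel--Serre bordification. The boundary of the latter is equivariantly equivalent to the Tits building \cite{BS}. The $\Gamma$-orbits of simplices of the building correspond to the proper standard parabolic subgroups. Hence $H_c^\ast(Y_n;V)$ is the total cohomology of
\[
 \bigoplus_P\Omega^\ast(\Gamma_P\backslash X_n;V)[-r(P)].
\]
Here $P=LN$ runs over all standard parabolic subgroups, $\Gamma_P=\Gamma\cap P$, and $r(P)$ is the number of blocks.

Averaging over $\Gamma_N\backslash N$ is a quasi-isomorphism onto the $N$-invariant forms, by Nomizu's theorem. It turns the pull-back maps into constant terms. The $N$-invariant forms are the $(\fg,K)$-cochains of $V$ tensored with the module induced from $C^\infty(\Gamma_L\backslash L)$. By \cite[Theorem 18]{F1}, the inclusion of the automorphic forms in $C^\infty(\Gamma_L\backslash L)$ is an isomorphism on cohomology with finite dimensional coefficients. (Franke divides by the split center. Restoring it changes neither side, by the Poincar\'e lemma for smooth functions and for exponential polynomials.) The formula in the proof of Lemma \ref{lem:kostant} shows that the inclusion remains a cohomology isomorphism after induction.
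\end{proof}

\section{Automorphic forms of level one}

\subsection{Letters and segments}

A \emph{letter} of \emph{size} $m$ is a pair $x=(\pi,c)$ as follows. First, $\pi$ is a cuspidal automorphic representation of $PGL(m)$ over $\QQ$ which is unramified at every prime. Second, $c$ is a real number such that the infinitesimal character of $\pi_\infty|\det|^c$ consists of $m$ distinct integers. We call these the entries of $x$, and we call $c$ its \emph{center}.

A letter of size one is a character $|\cdot|^u$ with $u\in\ZZ$. We call it a \emph{point} and identify it with $u$. All other letters are \emph{large}.

By Clozel's purity lemma \cite[Lemme 4.9]{Cl}, $\pi_\infty$ is tempered. So it is a product $D_{w_1}\times\cdots\times D_{w_r}$, with one more factor $1$ or $\sgn$ when $m$ is odd. Here $D_w$ is the discrete series of $GL(2,\RR)$ with infinitesimal character $\pm w/2$, and $0<w_1<\cdots<w_r$. We call the pairs of entries $\{c-w_i/2,\,c+w_i/2\}$ the \emph{arcs} of $x$. When $m$ is odd there is also the \emph{middle entry} $c$.

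The following is part of the classification in motivic weight at most $22$.

\begin{thm}[Chenevier--Lannes {\cite[Theorem F]{CL}}]\label{thm:CL}
If $m=2$ then either $w_1=11$ and $\pi$ belongs to the discriminant $\Delta$, or $w_1\geq15$. If $m\geq3$ then $w_r\geq19$.
\end{thm}

A \emph{support} is a finite set $\phi$ of letters with disjoint entries. A \emph{link} of $\phi$ is a pair of its letters of the form $(\pi,c)$, $(\pi,c+1)$, called the \emph{lower} and \emph{upper} letter. A \emph{segment} is a support of the form
\[
 T=\{(\pi,c),(\pi,c+1),\dots,(\pi,c+h-1)\}.
\]
Its center is $c(T)=c+(h-1)/2$. A segment of points is an interval of integers.

By M{\oe}glin and Waldspurger \cite{MW1}, a support carries a twist of a discrete automorphic representation exactly when it is a segment $T$, and the representation is then unique. Let $\Sp(T)$ be its module of level one vectors. Its only nonzero cuspidal constant term lists the letters in increasing order. Up to the twist by $|\det|^{c(T)}$,
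\begin{equation}\label{eq:speh}
 \Sp(T)\cong u(D_{w_1},h)\times\cdots\times u(D_{w_r},h),
\end{equation}
with a character of $GL(h,\RR)$ as one more factor when $m$ is odd. The Speh representation $u(D_w,h)$ of $GL(2h,\RR)$ is cohomologically induced from $GL(h,\CC)$. So by \cite{Sp}, \cite{VZ},
\begin{equation}\label{eq:spehdegree}
 b(u(D_w,h))\geq\tfrac12\bigl(h(2h+1)-h^2\bigr)=h+\tbinom h2.
\end{equation}
Put $J(T)=\Sp(T)\otimes\CC[\log|\det|]$. This is a union of iterated extensions of $\Sp(T)$, so $b(J(T))\geq b(\Sp(T))$.

\subsection{Exchanging segments}

Let $T,T'$ be segments with disjoint entries. A subscript $s$ will denote a twist by $|\det|^s$. We say that $T$ and $T'$ \emph{commute} if the global intertwining operator
\[
 \Sp(T)_s\times\Sp(T')\to\Sp(T')\times\Sp(T)_s
\]
is holomorphic and invertible at $s=0$. Segments with the same center commute, since intertwining operators for discrete data are holomorphic and unitary on the unitary axis \cite[VI.2]{MW2}.

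\begin{lem}\label{lem:exchange}
Let $U=[u_-,u_+]$ be a segment of points. Let $T$ be a segment of letters of even size, all of whose arcs have one end on each side of $U$. Suppose that neither $u_--\frac12$ nor $u_++\frac12$ is the center of a letter of $T$. Then $U$ and $T$ commute.
\end{lem}

\begin{proof}
The operators in the two directions are inverse to each other by the functional equation. So it is enough to show that both are holomorphic. We treat the one which moves $U$ to the right. The other is symmetric and uses the condition on $u_-$.

Embed $\Sp(U)$ and $\Sp(T)$ in the products of their letters. Our operator is the restriction of a composite of operators, each moving one point $u$ past one letter $(\pi,c)$. Put $z=u-c+s$. By the Gindikin--Karpelevich formula such an operator is the archimedean intertwining integral multiplied by
\[
 L(z,\pi^\vee)/L(z+1,\pi^\vee),
\]
where $L$ is the finite part of the standard $L$-function.

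We first show that the archimedean operator is holomorphic at $s=0$. It suffices to move $|\cdot|^z$ past one factor $D_w$. At $s=0$ the numbers $z\pm w/2$ are integers and $|z|<w/2$. For either parity of $a$ there is an embedding
\[
 D_w\subset|\cdot|^{w/2}\sgn^a\times|\cdot|^{-w/2}\sgn^{a+w+1}.
\]
The intertwining integral of $GL(2,\RR)$ for two characters with ratio $|\cdot|^t\sgn^\epsilon$ has poles only at integers $t\leq0$ with $t\equiv\epsilon\bmod2$. For the first character $t=z-w/2$, and we choose $a$ of the opposite parity. For the second $t=z+w/2>0$. So there is no pole.

For each letter the product of the scalar factors over $u\in U$ telescopes to
\[
 L(u_--c+s,\pi^\vee)/L(z_0+s,\pi^\vee),\qquad z_0=u_++1-c.
\]
The numerator is entire \cite{GJ}. We have $z_0\in\frac12\ZZ$, and $z_0\neq\frac12$ by hypothesis. If $z_0\geq1$ then $L(z_0,\pi^\vee)\neq0$, by the Euler product and \cite{JS}. If $z_0\leq0$ the same follows from the functional equation, because the gamma factors $\Gamma(z_0+w_i/2)$ are finite.
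\end{proof}

\begin{defn}
A total order $\prec$ on a set of segments with disjoint entries is \emph{admissible} if, whenever $T\prec T'$, either $c(T)\leq c(T')$ or the two segments, in some order, satisfy the hypotheses of Lemma \ref{lem:exchange}.
\end{defn}

Any order by weakly increasing centers is admissible, and so is the restriction of an admissible order to a subset. If two segments are joined by a link, then the one containing the lower letter is the smaller in every admissible order.

\subsection{Eisenstein series}

Automorphic forms decompose by cuspidal support \cite[III.2]{MW2}, \cite{FS}. Let $\cA(\phi)$ be the summand with support $\phi$. For each ordered partition $\Phi=(\phi_1,\dots,\phi_r)$ of $\phi$ the constant term has a component
\[
 c_\Phi:\cA(\phi)\to\cA(\Phi):=\cA(\phi_1)\times\cdots\times\cA(\phi_r).
\]
A \emph{word} $w$ is an ordered partition into single letters. Let $D(w)$ be the set of links whose upper letter comes before the lower one in $w$.

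Partitions of $\phi$ into segments correspond to sets $C$ of links, namely the links which are cut. For each $C$ list the segments as $T_1,\dots,T_r$ with weakly decreasing centers, and put
\[
 J_C=J(T_1)\times\cdots\times J(T_r).
\]
A vector $f\in\Sp(T_1)\times\cdots\times\Sp(T_r)$ extends to a family $f_s$, $s\in\CC^r$, whose restriction to $K$ is constant. Let $E(f,s)$ be its Eisenstein series. The map $f\otimes\partial\mapsto\partial f_s|_{s=0}$, where $\partial$ is a differential operator in $s$ with constant coefficients, is a linear isomorphism onto $J_C$. Define a $K$-equivariant linear map
\[
 e_C:J_C\to\cA(\phi)
\]
by sending $\partial f_s|_{s=0}$ to Franke's main value of $\partial E(f,s)$ at $0$. This is the constant Laurent coefficient along a fixed line through $0$ which does not lie in the polar set.

\begin{thm}[Franke {\cite[Theorem 14]{F1}}]\label{thm:franke}
$\cA(\phi)=\sum_Ce_C(J_C)$.
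\end{thm}

Franke proves that the quotients of a finite filtration of the space of automorphic forms are spanned by main values of derivatives of Eisenstein series. These are induced from discrete data with parameter in the closed positive chamber, and one datum from each Weyl conjugacy class suffices. By \cite{MW1} the classes with support $\phi$ are the ones just listed.

\begin{lem}\label{lem:constant}
\begin{enumerate}
\item $c_we_C=0$ unless $D(w)\subseteq C$.
\item If $\Phi=(T'_1,\dots,T'_r)$ lists the segments of $C$ in decreasing order for an admissible order, then $c_\Phi e_C$ is a bijection of $J_C$ onto $J(T'_1)\times\cdots\times J(T'_r)$.
\item There is a word $w$ with $D(w)=C$ such that $c_we_C$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
We use the formula for the constant terms of an Eisenstein series \cite[II.1.7]{MW2}. Since the letters are distinct, different terms of that formula contribute to different components $c_\Phi$. The words which occur are the shuffles of the increasing words of $T_1,\dots,T_r$. This gives (1).

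In (2) the relevant term is $M(s)f_s$, where $M(s)$ is the intertwining operator which reorders the segments. In a reduced decomposition of this permutation every exchange involves two commuting segments. So $M(s)$ is holomorphic and invertible at $0$, and it induces a bijection on derivatives at $0$.

For (3), refine $\Phi$ by writing each segment in increasing order.
\end{proof}

\section{The complex $\cL(\phi)$}

For a support $\phi$ put
\[
 \cL(\phi)=\bigoplus_{\Phi=(\phi_1,\dots,\phi_r)}\cA(\Phi)[-r].
\]
Let $V$ be algebraic with highest weight $\lambda$. Twisting $V$ by a power of $|\det|$ does not change the local system on $Y_n$. So Proposition \ref{prop:boundary} and Wigner's lemma give
\begin{equation}\label{eq:sum}
 H_c^\ast(Y_n;V\otimes\chi)\cong\bigoplus_\phi H^\ast\bigl(\cL(\phi)\otimes V\otimes\chi|\det|^{-(n+1)/2}\bigr),
\end{equation}
where $\phi$ runs over the supports with entries $S=\{i-\lambda_i\mid1\leq i\leq n\}$.

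A \emph{state} is a function from the links of $\phi$ to $\{-1,0,1\}$. We order states pointwise. Given $\Phi$ and a set $C_j$ of links in each block $\phi_j$, define a state as follows. Its value is
\begin{itemize}
\item[$1$] on the links in the $C_j$, and on the links whose upper letter is in an earlier block than the lower one;
\item[$0$] on the other links which lie inside a block;
\item[$-1$] on the links whose lower letter is in an earlier block than the upper one.
\end{itemize}
We assign this state to the $K$-invariant subspace of $\cA(\Phi)$ induced from $\bigotimes e_{C_j}(J_{C_j})$. Let $\cL_\sigma$ be the sum of the subspaces with state $\sigma$.

\begin{lem}
As a vector space $\cL(\phi)=\bigoplus_\sigma\cL_\sigma$. If $\cU$ is a downward closed set of states then $\bigoplus_{\sigma\in\cU}\cL_\sigma$ is a subcomplex of modules.
\end{lem}

\begin{proof}
The subspaces span by Theorem \ref{thm:franke}. If a word $w$ refines $\Phi$, give the pair $(\Phi,w)$ the state defined by $C_j=D(w|\phi_j)$. By Lemma \ref{lem:constant}, $c_w$ kills the subspace of $\cA(\Phi)$ with state $\sigma$ unless $(\Phi,w)$ has state $\leq\sigma$. Also, $c_w$ is injective on that subspace for some $w$ with state exactly $\sigma$.

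Apply this to a maximal state occurring in a sum of vectors. We see that the sum of the $\cL_\sigma$ is direct. We also see that the part of $\cA(\Phi)$ with states in $\cU$ is the common kernel of the $c_w$ for which the state of $(\Phi,w)$ is not in $\cU$. This kernel is a submodule. Refining $\Phi$ with $w$ fixed can only lower the state, so these kernels form a subcomplex.
\end{proof}

Suppose $\tau$ assigns values to some of the links. Then the states which extend $\tau$ form a subquotient complex $\cL^\tau(\phi)$. For a fixed set of links, the $\cL^\tau(\phi)$ are the quotients of a finite filtration of $\cL(\phi)$. Each of them is filtered in turn by the complexes $\cL^\sigma(\phi)$, where $\sigma$ is a state extending $\tau$.

The next statement is a form of Langlands' combinatorial lemma. We will need the freedom it leaves in the choice of order.

\begin{prop}\label{prop:cancel}
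If the state $\sigma$ takes the value $1$ then $\cL^\sigma(\phi)$ is exact. Otherwise let $T_1\prec\cdots\prec T_r$ be any admissible order of the segments obtained by cutting the links with $\sigma=-1$. Then the inclusion
\[
 (J(T_1)\times\cdots\times J(T_r))[-r]\subseteq\cL^\sigma(\phi)
\]
is a quasi-isomorphism.
\end{prop}

\begin{proof}
In either case cut the links with $\sigma\neq0$ and choose an admissible order on the segments. Every $\Phi$ which contributes to $\cL^\sigma(\phi)$ has blocks which are unions of segments. Write the segments of each block in decreasing order. Then $\Phi$ becomes a list of all the segments, with a bar at every ascent and at some of the descents.

This $\Phi$ contributes exactly when the upper segment comes first for each link with $\sigma=1$, and the lower segment comes first for each link with $\sigma=-1$. (In the second case the two segments are automatically in different blocks.) The condition depends on the list and not on the bars. By Lemma \ref{lem:constant}(2), the constant term identifies the contribution of $\Phi$ with the product of the $J(T)$ in the order of the list.

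A component of the differential splits one block in two. If it only inserts a bar in the list, it is an isomorphism, by coassociativity. Otherwise it lowers the number of pairs of segments which appear in decreasing order. Filter by this number. The associated graded complex is a sum over lists, and each summand is the total complex of a cube of isomorphisms with one direction for each descent. So it is exact unless the list is increasing. The increasing list occurs if and only if $\sigma$ omits the value $1$.
\end{proof}

\section{Borel classes}

In this section $\phi$ consists of the points $1,\dots,n$. The corresponding summand of the cohomology was described by Franke \cite{F2}. We derive the form of the answer that we need from Proposition \ref{prop:cancel}. For $\chi=1$ the tensor algebra which appears is the one proposed in \cite{BCGP}.

Let $h^k(n,\chi)$ be the dimension in degree $k$ of this summand of $H_c^\ast(Y_n;\chi)$. Let $I$ run over the nonempty finite sets of odd integers $\geq3$. Write $m(I)=\max I$ and $\|I\|=\sum_{i\in I}(2i-1)$.

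\begin{thm}\label{thm:borel}
\begin{align*}
 1+\sum_{n\geq1,\,k}h^k(n,1)x^nq^k&=\frac{1+xq}{1-\sum_Ix^{m(I)}q^{\|I\|+1}},\\
 1+\sum_{n\geq1,\,k}h^k(n,\det)x^nq^k&=\frac{1+x^2q^3}{1-\sum_Ix^{m(I)+1}q^{\|I\|+m(I)+2}}.
\end{align*}
\end{thm}

\begin{proof}
By Proposition \ref{prop:cancel} we may replace $\cL(\phi)$ by the subcomplex of states $\leq0$. Its terms are $J(U_1)\times\cdots\times J(U_r)$, where $U_1<\cdots<U_r$ are intervals. After the twist in \eqref{eq:sum}, such a term is the unnormalized induction from $P=LN$ of the ring $\CC[t_1,\dots,t_r]$, where $t_i$ is $\log|\det|$ of the $i$th block. These functions are invariant under all upper triangular unipotent matrices. So the constant term maps between them are inclusions.

The cochain complex of this term is $C^\ast(\mathfrak p,K\cap L;\CC[t_1,\dots,t_r]\otimes\chi)$. Restriction from $\mathfrak p$ to $\mathfrak l$ is a quasi-isomorphism. Indeed it is the projection on the generalized weight zero part for the center of $\mathfrak l$, and the other weights are exact by Cartan's formula. It also commutes with shrinking $P$. We are left with tensor products of the complexes
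\[
 C^\ast(\mathfrak{gl}_m,O(m);\CC[t]\otimes\chi)=B_m\otimes\CC[t,dt],
\]
and with the maps given by restricting forms to block diagonal matrices.

The space $B_m$ of invariant forms on $X_m$ is known from the cohomology of the compact dual $SU(m)/SO(m)$. Let $\omega_i=\operatorname{tr}((X^{-1}dX)^{2i-1})$ be the Borel form. It vanishes on $X_m$ for $i>m$. For $\chi=1$,
\[
 B_m=\Lambda(\omega_i\mid i\text{ odd},\ 3\leq i\leq m).
\]
For $\chi=\det$ and $m$ even, $B_m$ is this exterior algebra multiplied by the Euler form, which has degree $m$. For $\chi=\det$ and $m$ odd, $B_m=0$. On block diagonal matrices the $\omega_i$ add and the Euler forms multiply. Thus $B=\bigoplus_{m\geq0}B_m$ is a coalgebra, and our complex is quasi-isomorphic to the rank $n$ part of its cobar construction. Its cohomology is the rank $n$ part of $\Ext_A(\CC,\CC)$, graded by total degree, where $A$ is the dual algebra.

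Let $\xi_i$ be dual to $\omega_i$ and put $\xi_I=\prod_{i\in I}\xi_i$. Then $A$ is the subalgebra of $\CC[y]\otimes\Lambda(\xi_3,\xi_5,\dots)$ with the following basis over $\CC[y]$.
\begin{enumerate}
\item For $\chi=1$, $y$ has rank $1$ and degree $0$. The basis consists of $1$ and the $y^{m(I)}\xi_I$.
\item For $\chi=\det$, $y$ has rank $2$ and degree $2$. The basis consists of $1$ and the $y^{(m(I)+1)/2}\xi_I$.
\end{enumerate}
The product of two basis elements other than $1$ lies in $yA$. So the augmentation ideal of $A/yA$ has square zero, and $\Ext_{A/yA}(\CC,\CC)$ is a tensor algebra. It has one generator for each $I$, with the rank of the basis element and degree one higher.

The multiplicative change of rings spectral sequence for $\CC[y]\to A\to A/yA$ starts with this tensor algebra tensored with $\Ext_{\CC[y]}(\CC,\CC)=\Lambda(\varepsilon)$. The class $\varepsilon$ survives because $y$ is indecomposable in $A$. So the spectral sequence collapses, and this gives both formulas.
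\end{proof}

\begin{cor}\label{cor:borel}
If $U$ is an interval of $m$ points then $b(\cL(U))\geq2m-1$. Also $h^{2n-1}(n,1)=p(n-1)$, while $h^{2n-1}(n,\det)$ is $1$ for $n=2$ and $0$ otherwise.
\end{cor}

\begin{proof}
After a twist we may assume $U=\{1,\dots,m\}$. The only coefficients which contribute are then the two characters in the theorem. Now compute $k-2n$ for each monomial $x^nq^k$ in the formulas. It is $-1$ for $xq$ and for $x^2q^3$. In the first denominator it is $\geq0$, with equality for a set $I$ exactly when $I$ has one element. In the second denominator it is $\geq2$ for every $I$.
\end{proof}

\begin{rem}
By Theorem \ref{thm:CL} there are no other supports with entries $\{1,\dots,n\}$ when $n\leq11$. For example, the theorem and \eqref{eq:PD} give classes for $SL(6,\ZZ)$ in degrees $0,5,5,8,9,10$. This agrees with the machine computation in \cite{EGS}.
\end{rem}

\begin{cor}\label{cor:uncut}
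Let $U$ be an interval of $m$ points and let $\tau$ assign the value $0$ to $t$ of its links. Then $b(\cL^\tau(U))\geq2m-1-2t$.
\end{cor}

\begin{proof}
Use induction on $t$. Let $\tau'$ be obtained by forgetting one link, and let $U'<U''$ be the intervals on its two sides. In $\cL^{\tau'}(U)$ the part where this link has value $1$ is exact. The part where it has value $-1$ contains $\cL^{\tau'}(U')\times\cL^{\tau'}(U'')$ as a quasi-isomorphic subcomplex. Both claims follow from Proposition \ref{prop:cancel}, one state at a time. So there is an exact triangle
\[
 \cL^{\tau'}(U')\times\cL^{\tau'}(U'')\to\cL^{\tau'}(U)\to\cL^\tau(U).
\]
By induction and Lemma \ref{lem:kostant}, the first term has $b\geq2m-2t$ and the second has $b\geq2m+1-2t$. The long exact sequence finishes the proof.
\end{proof}

\section{Cusp forms}

Now let $\phi$ be any support, with $n$ entries. A \emph{gap} is a maximal interval of integers which are not entries and which lie between two entries. Let $d$ be the number of gaps. For the supports in \eqref{eq:sum} this is the number $d$ of Theorem \ref{thm:twisted}.

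\subsection{The idea}

A \emph{run} is a maximal interval of points of $\phi$. We would like to apply Corollary \ref{cor:borel} to each run. However, when the segments are ordered by their centers, a segment of large letters may fall in the middle of a run. Lemma \ref{lem:exchange} lets us move it to one end, provided the run is not cut at the center of one of its letters. So we fix the values of the links at those centers in advance. Corollary \ref{cor:uncut} bounds what this costs.

\subsection{Separating the runs}

Identify the link between the points $u$ and $u+1$ with the number $u+\frac12$. Call it \emph{free} if it is not the center of a letter of $\phi$. Links between large letters are never free.

Let $\tau$ assign values in $\{-1,0\}$ to all the links which are not free. Cutting those with $\tau=-1$ divides $\phi$ into segments, which we call \emph{pieces}. Give each piece a \emph{position}. This is one of its free links if it has any, and its center otherwise. List the pieces as $Z_1,\dots,Z_l$ with weakly increasing positions.

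\begin{prop}\label{prop:product}
Concatenation of ordered partitions gives a quasi-isomorphism
\[
 \cL^\tau(Z_1)\times\cdots\times\cL^\tau(Z_l)\to\cL^\tau(\phi).
\]
\end{prop}

\begin{proof}
If two pieces are joined by a link then the lower one comes first. So the map is defined, and it respects the filtrations by states. Fix a state $\sigma$ extending $\tau$. If $\sigma$ takes the value $1$ then both graded pieces are exact. Otherwise order the segments of $\sigma$ first by the piece containing them and then by their centers. By Proposition \ref{prop:cancel} it suffices to show that this order is admissible.

Two segments of points appear in the order of their centers. So do two segments whose pieces have no free link. It remains to consider a segment $U=[u_-,u_+]$ of points in a piece $Z$ whose position is a free link $f$, together with a piece $T$ of large letters. If these are out of order, then $c(T)$ lies in the closed interval with ends $c(U)$ and $f$. In particular it lies in the convex hull of $Z$. We check the hypotheses of Lemma \ref{lem:exchange}.

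If the letters of $T$ had odd size, their middle entries would form an interval centered at $c(T)$, and this interval would meet $Z$. So they have even size. The entries of each factor in \eqref{eq:speh} form two disjoint intervals placed symmetrically about $c(T)$, and each arc has one end in each of them. The interval $Z$ misses both, so it lies between them.

Suppose that $a=u_--\frac12$ is the center of a letter of $T$. The links inside $Z$ which $\sigma$ cuts are free, so $u_-=\min Z$. The centers of the letters of $T$ are consecutive half-integers. They include $a$ and they do not include $f>a$. So the largest of them, $a'$, is less than $f$. The links $a+1,\dots,a'$ lie inside $Z$ and are not free. Hence they are not cut, and $u_+>a'$. Therefore
\[
 c(T)\leq\tfrac12(a+a')<\min(c(U),f),
\]
which is a contradiction. The case of $u_++\frac12$ is symmetric.
\end{proof}

\subsection{The estimate}

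An arc \emph{covers} the numbers strictly between its ends. Two arcs \emph{cross} if each covers exactly one end of the other. An arc is \emph{nested} in another if the other covers both of its ends. For a run $R$ let $m_R$ be its length, and let its \emph{depth} $\iota_R$ be the number of arcs covering it.

For an arc $\alpha$ let $\kappa(\alpha)$ be the number of arcs crossing it, $\nu(\alpha)$ the number of arcs nested in it, and $\mu(\alpha)$ the number of middle entries it covers. Put
\[
 g(\alpha)=\tfrac12\kappa(\alpha)+2\nu(\alpha)+\mu(\alpha)+\sum_{R\text{ covered by }\alpha}\Bigl(m_R-\frac1{\iota_R}\Bigr).
\]
All the terms are nonnegative.

For a large letter $x$ let $\eta(x)=1$ if $x$ has odd size or if its center is a link between two points. These cases exclude each other. Otherwise let $\eta(x)=0$. Define
\[
 v(x)=\sum_{\alpha\text{ an arc of }x}(g(\alpha)-3)-2\eta(x).
\]

\begin{prop}\label{prop:estimate}
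$b(\cL(\phi))\geq2n-1-d+\sum_xv(x)$, where $x$ runs over the large letters.
\end{prop}

\begin{proof}
It suffices to bound $b(\cL^\tau(\phi))$ for $\tau$ as in Proposition \ref{prop:product}, since the complex is exact when $\tau$ takes the value $1$. Let $a$ be the number of arcs, $o$ the number of middle entries, and $s$ the number of pieces made of large letters. Let $t_R$ be the number of links in the run $R$ which are not free.

By Corollary \ref{cor:uncut}, the values of $b$ on the pieces of $R$ add up to at least $2m_R-1-2t_R$. Indeed a cut link costs $1$ and an uncut link costs $2$. For a piece $T$ of large letters we have $\cL^\tau(T)=J(T)[-1]$.

Apply Lemma \ref{lem:kostant} to the product of the pieces, and again to each product \eqref{eq:speh}. Whatever the order of the factors, an arc and a point or middle entry which it covers give one inversion. Two arcs in different factors give at least one inversion if they cross, and two if they are nested. The $h$ arcs in one factor $u(D_w,h)$ cross each other, and \eqref{eq:spehdegree} supplies one degree for each of these arcs and one for each pair. So
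\[
 b(\cL^\tau(\phi))\geq s+a+\sum_\alpha\bigl(\tfrac12\kappa+2\nu+\mu\bigr)(\alpha)+\sum_R(2m_R-1-2t_R+\iota_Rm_R).
\]
Now $n=\sum m_R+2a+o$ and $o+\sum t_R\leq\sum\eta(x)$. If $\rho$ is the number of runs of depth zero, we get
\[
 b(\cL^\tau(\phi))\geq2n+s-\rho+\sum_xv(x).
\]

It remains to see that $\rho\leq s+d+1$. At most $d+1$ runs start at the smallest entry or just after a gap. Any other run starts at $u+1$, where $u$ is an entry of a large letter $(\pi,c)$. If the run has depth zero then $u$ is the largest entry of that letter. Also $(\pi,c+1)\notin\phi$, since $u+1$ is a point. So $u$ is the largest entry of a piece, and there are at most $s$ such runs.
\end{proof}

The weights of the cusp forms enter in the next lemma.

\begin{lem}\label{lem:count}
\begin{enumerate}
\item If the outermost arc of $x$ covers no gap then $v(x)\geq0$. The inequality is strict unless $x$ comes from $\Delta$.
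\item If $d=0$ and $\phi$ has a large letter then $\sum v(x)>0$.
\item In general $\sum v(x)\geq-10d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha_1,\dots,\alpha_r$ be the arcs of $x$ from the inside out and write $\eta=\eta(x)$. If $\eta=1$ then each $\alpha_j$ covers the middle entry of $x$ or a run of length at least $2$. So, without counting any arcs of other letters,
\begin{equation}\label{eq:own}
 g(\alpha_j)\geq2(j-1)+\eta.
\end{equation}

(1) Let $\alpha=\alpha_r$. It covers $\ell=w_r-1$ integers, all of which are entries. Hence $\ell=\kappa+2\nu+\mu+\sum m_R$ and
\begin{equation}\label{eq:outer}
 g(\alpha)-\frac\ell2=\nu(\alpha)+\frac{\mu(\alpha)}2+\sum_R\Bigl(\frac{m_R}2-\frac1{\iota_R}\Bigr).
\end{equation}
A term of the last sum is $\geq-\frac12$ if $\iota_R=1$ and is $\geq0$ otherwise. Between two successive runs of depth one under $\alpha$ there is an entry of a large letter. It is either a middle entry or the end of an arc which covers neither run and so lies between them. Each such place contributes at least $\frac12$ to $\nu+\mu/2$. Therefore $g(\alpha)\geq(\ell-1)/2$.

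If $x$ has size at least $3$ then $\ell\geq18$ by Theorem \ref{thm:CL}. Using \eqref{eq:own} for $j<r$ we obtain
\[
 v(x)\geq\tfrac{17}2+(r-1)(r-2+\eta)-3r-2\eta=\tfrac32+(r-3)(r-3+\eta)>0.
\]

Suppose $x$ has size $2$, so that $\ell=10$ or $\ell\geq14$. If $\eta=0$ then $v(x)\geq\frac92-3>0$. If $\eta=1$, the run containing the center of $x$ has length at least $2$. Its term in \eqref{eq:outer} exceeds the bound we used for it by at least $\frac12$. So $g(\alpha)\geq\ell/2$ and $v(x)\geq\ell/2-5$. This proves (1).

(2) By (1) we may assume that every large letter comes from $\Delta$. Let $x$ be the leftmost one, with arc $\alpha=\{u,u+11\}$. We may assume that $\eta(x)=1$, so that $u+5$ and $u+6$ lie in one run $R$. We need to show that \eqref{eq:outer} is positive.

All ends of arcs covered by $\alpha$ are left ends, and those arcs extend beyond $\alpha$. So a run under $\alpha$ has depth one only if it starts at $u+1$. If $R$ starts there, its term is at least $2$ and no term is negative. Otherwise its term is at least $\frac12$. The sum can then vanish only if $\{u+1\}$ is a run and $m_R=\iota_R=2$. But in that case $u+2$ and $u+4$ are both left ends of arcs, which forces $\iota_R\geq3$.

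(3) For any large letter, \eqref{eq:own} gives $v(x)\geq r^2-4r+(r-2)\eta\geq-4$. Assign each letter whose outermost arc covers a gap to one such gap. If $N$ letters are assigned to the same gap, any two of their outermost arcs cross or are nested. Each pair adds at least $1$ to the sum of their values, and this was not counted in \eqref{eq:own}. So the sum is at least $\binom N2-4N\geq-10$. The remaining letters have $v\geq0$ by (1).
\end{proof}

\subsection{Proof of Theorems \ref{thm:main}, \ref{thm:twisted} and \ref{thm:compact}}

Take $V$ trivial in \eqref{eq:sum}, so that $d=0$. If $\phi$ has a large letter then $b(\cL(\phi))>2n-1$, by Proposition \ref{prop:estimate} and Lemma \ref{lem:count}(2). So in degrees $k\leq2n-1$ only the support consisting of points contributes. Corollary \ref{cor:borel} now gives Theorem \ref{thm:compact}, and Theorem \ref{thm:main} follows by \eqref{eq:PD}.

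For general $V$, the highest weights of $V$ and $V^\ast$ have the same number $d$ of jumps. By Proposition \ref{prop:estimate} and Lemma \ref{lem:count}(3), every support which contributes to $H_c^\ast(Y_n;V^\ast\otimes\chi)$ has $b(\cL(\phi))\geq2n-1-11d$. Together with \eqref{eq:PD} this proves Theorem \ref{thm:twisted}.\qed

\section{Tropical Jacobians}

The Jacobian extends to a map $M_n^{trop}\to A_n^{trop}$ from the moduli space of tropical curves of genus $n\geq2$ to that of principally polarized tropical abelian varieties. The source has no compactly supported rational cohomology below degree $2n$. This is Willwacher's vanishing theorem for the graph complex \cite{W}, as interpreted by Chan, Galatius and Payne \cite{CGP}. The corresponding question for the target was raised in \cite{BBCMMW}.

Let $A_n$ be the moduli space of principally polarized complex abelian varieties of dimension $n$. We use two facts from \cite{BBCMMW}; see also \cite{BCGP}.
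\begin{enumerate}
\item $H_c^k(A_n^{trop};\QQ)$ is dual to the top weight quotient of $H^{n(n+1)-k}(A_n;\QQ)$.
\item $A_{n-1}^{trop}$ is closed in $A_n^{trop}$ with complement $Y_n$, and the restriction map on rational $H_c^\ast$ is zero.
\end{enumerate}

\begin{cor}
$H_c^k(A_n^{trop};\QQ)$ is zero for $k<2n$ and has dimension $p(n)$ for $k=2n$. Equivalently, the top weight quotient of $H^j(A_n;\QQ)$ is zero for $j>n(n-1)$ and has dimension $p(n)$ for $j=n(n-1)$.
\end{cor}

\begin{proof}
By (2) there are short exact sequences
\[
 0\to H_c^k(A_n^{trop})\to H_c^{k+1}(Y_{n+1})\to H_c^{k+1}(A_{n+1}^{trop})\to0.
\]
By Theorem \ref{thm:compact} the middle term is zero for $k<2n$. This gives the vanishing for every $n$. For $k=2n$ the right hand term is therefore zero, and the middle term has dimension $p(n)$. The second statement follows from (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMP}
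A.~Ash, J.~Miller, and P.~Patzt, \emph{Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n\ZZ$ and $GL_n\ZZ$}, arXiv:2404.13776.

\bibitem{BS}
A.~Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem{BW}
A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{BBCMMW}
M.~Brandt, J.~Bruce, M.~Chan, M.~Melo, G.~Moreland, and C.~Wolfe, \emph{On the top-weight rational cohomology of $\mathcal A_g$}, Geom. Topol. \textbf{28} (2024), 497--538.

\bibitem{Br}
F.~Brown, \emph{Bordifications of the moduli spaces of tropical curves and abelian varieties, and unstable cohomology of $GL_g(\ZZ)$ and $SL_g(\ZZ)$}, arXiv:2309.12753.

\bibitem{BCGP}
F.~Brown, M.~Chan, S.~Galatius, and S.~Payne, \emph{Hopf algebras in the cohomology of $\mathcal A_g$, $GL_n(\ZZ)$, and $SL_n(\ZZ)$}, arXiv:2405.11528.

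\bibitem{BMPSW}
B.~Br\"uck, J.~Miller, P.~Patzt, R.~Sroka, and J.~Wilson, \emph{On the codimension-two cohomology of $SL_n(\ZZ)$}, arXiv:2204.11967.

\bibitem{CGP}
M.~Chan, S.~Galatius, and S.~Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$}, J. Amer. Math. Soc. \textbf{34} (2021), 565--594.

\bibitem{CL}
G.~Chenevier and J.~Lannes, \emph{Automorphic forms and even unimodular lattices}, Ergeb. Math. Grenzgeb. (3), vol.~69, Springer, 2019.

\bibitem{CFP}
T.~Church, B.~Farb, and A.~Putman, \emph{A stability conjecture for the unstable cohomology of $SL_n\ZZ$, mapping class groups, and $\mathrm{Aut}(F_n)$}, Contemp. Math. \textbf{620} (2014), 55--70.

\bibitem{CP}
T.~Church and A.~Putman, \emph{The codimension-one cohomology of $SL_n\ZZ$}, Geom. Topol. \textbf{21} (2017), 999--1032.

\bibitem{Cl}
L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, Automorphic forms, Shimura varieties, and $L$-functions, Vol.~I, Academic Press, 1990, pp.~77--159.

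\bibitem{EGS}
P.~Elbaz-Vincent, H.~Gangl, and C.~Soul\'e, \emph{Perfect forms, K-theory and the cohomology of modular groups}, Adv. Math. \textbf{245} (2013), 587--624.

\bibitem{F1}
J.~Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998), 181--279.

\bibitem{F2}
\bysame, \emph{A topological model for some summand of the Eisenstein cohomology of congruence subgroups}, Eisenstein series and applications, Progr. Math., vol.~258, Birkh\"auser, 2008, pp.~27--85.

\bibitem{FS}
J.~Franke and J.~Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. \textbf{311} (1998), 765--790.

\bibitem{GJ}
R.~Godement and H.~Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math., vol.~260, Springer, 1972.

\bibitem{IKW}
K.~Igusa, J.~Klein, and E.~B. Williams, \emph{Outer automorphisms and the Jacobian}, arXiv preprint, 2005.

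\bibitem{JS}
H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta functions of $GL_n$}, Invent. Math. \textbf{38} (1976), 1--16.

\bibitem{LS}
R.~Lee and R.~H. Szczarba, \emph{On the homology and cohomology of congruence subgroups}, Invent. Math. \textbf{33} (1976), 15--53.

\bibitem{MW1}
C.~M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 605--674.

\bibitem{MW2}
\bysame, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math., vol.~113, Cambridge Univ. Press, 1995.

\bibitem{Sp}
B.~Speh, \emph{Unitary representations of $GL(n,\RR)$ with non-trivial $(\fg,K)$-cohomology}, Invent. Math. \textbf{71} (1983), 443--465.

\bibitem{VZ}
D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984), 51--90.

\bibitem{W}
T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. \textbf{200} (2015), 671--760.

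\end{thebibliography}
\end{document}
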